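\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}\newcommand{\PP}{\mathbb P^1}
\newcommand{\cO}{\mathcal O}\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\newcommand{\fo}{\mathfrak o}\newcommand{\fp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hb}[1]{\mathrm H_{\mathrm b}^{#1}}
\DeclareMathOperator{\PSL}{PSL}\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\crr}{cr}
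\DeclareMathOperator*{\avg}{avg}

\title{Volume classes and the third bounded cohomology of $\PGL_2$ of a field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the degree three real bounded cohomology of the discrete group $\PGL_2k$, together with its norm, for every field $k$. It is the space of measures on the compact space of complex places of $k$ that are odd under complex conjugation. A measure corresponds to the average of the hyperbolic volume classes of these places. Equivalently, every bounded solution of the five-term relation is, in exactly one way, an average of conjugates of the Bloch--Wigner dilogarithm. No measurability is assumed. We obtain the same description for the discrete groups $\PSL_2\R$ and $\PSL_n\C$, and we answer Farre's questions about the dimension of these spaces and the span of the volume classes.
\end{abstract}
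\maketitle

\section{Introduction}

The signed volume of hyperbolic tetrahedra is a bounded $3$-cocycle on $\PSL_2\C$. Its class $[\vol_3]$ has norm $v_3=1.01494\ldots$ and generates the \emph{continuous} bounded cohomology in degree three. A representation of a discrete group, however, pulls back every bounded class of the abstract group $\PSL_2\C$, continuous or not. To know all universal bounded invariants of representations, one must therefore compute the bounded cohomology of $\PSL_2\C$ made discrete. Throughout this paper, groups are discrete and coefficients are real.

Each field embedding $\sigma:k\to\C$ gives a volume class $\sigma^*[\vol_3]\in\Hb3(\PGL_2k)$. Using his results on dense representations, Farre \cite[Theorem 6.5]{Farre} found continuum many linearly independent classes of this kind for $\PSL_2\R$ and $\PSL_2\C$. He asked how large these bounded cohomology spaces are and whether volume classes span them \cite[Question 6.6]{Farre}. We show that every class is an \emph{average} of volume classes, over any field.

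A \emph{complex place} of $k$ is a map $\sigma:k\to\C\cup\{\infty\}$ which equals $\infty$ outside a valuation ring of $k$ and which, on that ring, is a homomorphism whose kernel is the maximal ideal. With pointwise convergence, the complex places form a compact space $X_k$. Let $\mathcal M^-(X_k)$ be the space of real Radon measures on $X_k$ that change sign under complex conjugation.

Classes in $\Hb3(\PGL_2k)$ are the same as bounded solutions of the five-term relation
\begin{equation}\label{five}
f(x)-f(y)+f\Big(\frac yx\Big)-f\Big(\frac{1-y}{1-x}\Big)+f\Big(\frac{1-y^{-1}}{1-x^{-1}}\Big)=0;
\end{equation}
see Section \ref{sec:solutions}. The volume class corresponds to the Bloch--Wigner function $D$, where $D(z)$ is the volume of the ideal tetrahedron $(\infty,0,1,z)$.

\begin{theorem}[Theorem \ref{thm:main}]\label{intro:main}
For every field $k$, the map
\[\mathcal M^-(X_k)\longrightarrow\Hb3(\PGL_2k),\qquad \mu\longmapsto f_\mu=\int_{X_k}D\circ\sigma\;d\mu(\sigma),\]
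is a linear bijection, and $\|f_\mu\|_\infty=v_3\|\mu\|$.
\end{theorem}

Bloch proved that a \emph{measurable} solution of \eqref{five} on $\C$ is a multiple of $D$ (Theorem \ref{bloch} below). Theorem \ref{intro:main} classifies the \emph{bounded} solutions. Some hypothesis is needed, since every alternating bi-multiplicative form $\omega$ on $k^\times$ gives a solution $\omega(x,1-x)$.

In higher rank, the volume class is replaced by the bounded Borel class $\beta_n$ of Bucher, Burger and Iozzi \cite{BBI}. Let $\iota_n:\PSL_2\C\to\PSL_n\C$ be the irreducible representation.

\begin{theorem}[Theorem \ref{thm:borel}]\label{intro:borel}
For all $n\ge2$, the map $\iota_n^*:\Hb3(\PSL_n\C)\to\Hb3(\PSL_2\C)$ is an isometric isomorphism. Every class in $\Hb3(\PSL_n\C)$ is represented by a bounded pointwise limit of linear combinations of Galois conjugates of the Borel cocycle.
\end{theorem}

Farre's questions are answered as follows. We assume the axiom of choice, and do not address the part of his question that concerns its absence.

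\begin{corollary}\label{intro:farre}
Let $\mathbb K$ be $\R$ or $\C$. Then $\Hb3(\PSL_2\mathbb K)\cong\mathcal M^-(X_{\mathbb K})$ is a Banach space of dimension $2^{\#\R}$. If $\sigma_1,\bar\sigma_1,\dots,\sigma_m,\bar\sigma_m$ are distinct embeddings $\mathbb K\to\C$, then
\[\Big\|\sum a_i\,\sigma_i^*[\vol_3]\Big\|_\infty=v_3\sum|a_i|.\]
The span of the volume classes is dense for pointwise convergence of solutions, but it is not dense in norm.
\end{corollary}

There is also a dual statement about scissors congruence. The pre-Bloch group $\mathcal P(k)$ is generated by symbols $[x]$, $x\in k\setminus\{0,1\}$, subject to the five-term relation. For $\xi\in\mathcal P(k)\otimes\R$, let $\|\xi\|_1$ be the infimum of $\sum|a_i|$ over all expressions $\xi=\sum a_i[x_i]$.

\begin{corollary}\label{intro:dual}
If $k$ has characteristic zero, then $v_3\|\xi\|_1=\max_{\sigma\in X_k}|D(\sigma\xi)|$. The completion of $\mathcal P(k)\otimes\R$ is the space of odd continuous functions on $X_k$.
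\end{corollary}

The link between bounded cohomology and the five-term relation is developed by Burger and Monod in \cite{BM}. The closest earlier computations for discrete groups concern $S$-arithmetic groups. Bucher and Monod \cite{BucherMonod}, and then Monod \cite{Flatmates}, showed that in a range of degrees their bounded cohomology comes from the archimedean factors. Those proofs realize the group as a lattice in a locally compact group, a tool that is already missing for the field $\Q(t)$. In the other direction, Soma \cite{Soma} and Farre \cite{Farre} construct many classes in degree three, and Monod and Zhou \cite{MZ} recently showed that free groups have bounded cohomology in every degree above one. These results give lower bounds. The difficulty in Theorem \ref{intro:main} is the upper bound.

Our proof recovers a place from an extreme point $f$ of the unit ball of solutions. After enlarging the field, $f$ attains its maximum at some $\alpha$, and we treat $(\infty,0,1,\alpha)$ as a regular ideal tetrahedron. The emphasis on maximal simplices comes from the Gromov--Thurston proof of Mostow rigidity \cite[Chapter 6]{Thurston}. We call $x$ small if moving a vertex by $x$ loses little volume. Six regular tetrahedra close up around an edge, and this forces sums and products of small elements to be small. Averaging over solvable groups shows that small elements exist and that $f$ is uniformly continuous.

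Next, an element that is idempotent up to an infinitesimal error splits $f$ into two solutions whose norms add. Averaging only produces approximate idempotents, but it does so at a definite rate, so repeated squaring converges to an exact one. Since $f$ is extreme, that idempotent is trivial. It follows that every element of $k$ is small or large, up to a bounded factor. This yields an absolute value. We show that it is archimedean and then apply Bloch's theorem.

Section \ref{sec:background} collects background and shows how to adjoin square roots. Section \ref{sec:gauge} defines smallness and proves the averaging estimates. Section \ref{sec:continuity} establishes continuity and the splitting. Theorem \ref{intro:main} is proved in Section \ref{sec:extreme}, and its consequences are derived in Section \ref{sec:applications}.

\section{Bounded cohomology and the five-term relation}\label{sec:background}

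We recall the dictionary between classes and solutions, and prove an extension lemma that lets us work over quadratically closed fields.

\subsection{Solutions and cocycles}\label{sec:solutions}
For four points of $\PP(k)$, no three equal, put $\crr(x_0,x_1,x_2,x_3)=\frac{[31][20]}{[21][30]}$, where $[ij]$ is the determinant of vectors representing $x_i$ and $x_j$. Thus $\crr(\infty,0,1,x)=x$.

A \emph{solution} on $k$ is a function $f:\PP(k)\to\R$ that vanishes at $0,1,\infty$, satisfies \eqref{five} for distinct $x,y\in k\setminus\{0,1\}$, and satisfies $f(1/x)=f(1-x)=-f(x)$. For infinite $k$ these symmetries follow from \eqref{five} \cite[Section 1]{Suslin}. Put $c=f\circ\crr$, with $c=0$ on tuples having a repetition. This identifies solutions with alternating $\PGL_2k$-invariant functions $c$ on $\PP(k)^4$ satisfying the cocycle identity $\delta c=0$. Indeed, \eqref{five} is that identity at $(\infty,0,1,x,y)$, and in this form it holds for all distinct $x,y\in\PP(k)$.

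Let $\cZ(k)$ be the space of bounded solutions. Its unit ball is compact for pointwise convergence. Stabilizers of points of $\PP(k)$ are solvable, so the bounded alternating invariant cochains on $\PP(k)$ compute bounded cohomology isometrically \cite[Theorem 7.5.3]{MonodBook}. There are no non-zero such cochains on triples. Hence
\[\Hb3(\PGL_2k)=\cZ(k)\quad\text{isometrically.}\]

We will use two standard consequences of \eqref{five}:
\begin{gather}
f(u)+f(v)-f(uv)=f\Big(\frac{u(1-v)}{1-uv}\Big)+f\Big(\frac{v(1-u)}{1-uv}\Big),\label{abel}\\
f(u^2)=2f(u)+2f(-u)=2f(u)-2f\Big(\frac u{1+u}\Big).\label{dup}
\end{gather}
By \eqref{dup}, $\cZ(k)=0$ in characteristic $2$. Also $\cZ(k)=0$ for finite $k$, since $\PGL_2k$ is then finite. The cocycle identity gives
\begin{equation}\label{cone}
c(\infty,a_0,a_1,a_2)-c(y,a_0,a_1,a_2)=\sum_{i\in\Z/3}c(\infty,y,a_i,a_{i+1}).
\end{equation}

\begin{lemma}\label{reflection}
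Let $f\in\cZ(k)$, $a_0,a_1,a_2\in k$ and $\eps>0$. If a finite set $\Phi\subset k$ is sufficiently invariant under translation by the $a_i$, then for every $y_0\in k$,
\[\Big|\avg_{y\in y_0+\Phi}\big(c(y,a_0,a_1,a_2)+c(-y,a_0,a_1,a_2)\big)-2c(\infty,a_0,a_1,a_2)\Big|<\eps.\]
\end{lemma}
\begin{proof}
The $i$th summand in \eqref{cone} changes sign under $y\mapsto a_i+a_{i+1}-y$. Its averages over $y_0+\Phi$ and $-y_0-\Phi$ therefore nearly cancel.
\end{proof}

\subsection{Places and volume}

\begin{theorem}[{Bloch \cite[Theorem 7.4.4]{Bloch}}]\label{bloch}
Every measurable solution on $\C$ is a real multiple of $D$.
\end{theorem}

We only need this for continuous solutions. Recall that $D$ is continuous on $\PP(\C)$, that $D(\bar z)=-D(z)$, and that $\max D=D(e^{i\pi/3})=v_3$.

\begin{lemma}\label{center}
Fix a valuation on a field $k$. Any five points of $\PP(k)$, no three equal, can be moved by $\PGL_2k$ so that no three have the same reduction.
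\end{lemma}
\begin{proof}
Send one point to $\infty$. Among triples of finite points choose one of least diameter, and apply an affine map making it integral of diameter one. At most two points now reduce to $\infty$. By minimality, no three have the same finite reduction.
\end{proof}

In this position cross ratios commute with reduction. Hence $D\circ\sigma\in\cZ(k)$ for every $\sigma\in X_k$, and $f_\mu$ is a solution with $\|f_\mu\|_\infty\le v_3\|\mu\|$.

\subsection{Adjoining square roots}

\begin{lemma}\label{quadratic}
Let $k$ be infinite of characteristic different from $2$, and let $k'/k$ be quadratic. Every $f\in\cZ(k)$ has exactly one Galois invariant extension in $\cZ(k')$, and this extension has the same norm.
\end{lemma}
\begin{proof}
The kernel of the map $\mathcal P(k)\otimes\Q\to\Lambda^2(k^\times\otimes\Q)$, $[x]\mapsto x\wedge(1-x)$, is naturally isomorphic to $K_3^{\mathrm{ind}}(k)\otimes\Q$ \cite[Theorem 5.2]{Suslin}. By transfer, this group injects into $K_3^{\mathrm{ind}}(k')\otimes\Q$. Thus $\mathcal P(k)\otimes\Q\to\mathcal P(k')\otimes\Q$ is injective. So $f$ extends to a solution $\tilde f$ on $k'$, possibly unbounded, which we may average to be Galois invariant. Let $\tilde c$ be its cocycle.

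Write $k'=k(\tau)$. The map $a\mapsto a-\tau$, $\infty\mapsto1$ identifies $\PP(k)$ with $T=k'^\times/k^\times$. Translations of $T$ are elements of $\PGL_2k$ fixing $\tau$. Inversion is an element of $\PGL_2k$ exchanging $\tau$ with its conjugate. Let $T^\pm$ be the solvable group they generate, and let $m$ be a $T^\pm$-invariant mean on $T$. The functions
\[b_1(a,b,d)=\tilde c(\tau,a,b,d),\qquad b_2(a,b,d)=\int c(y,a,b,d)\,dm(y)\]
on $T^3$ are alternating $T^\pm$-invariant primitives of $c$.

Every class in $\mathrm H^2(T;\R)$ is represented by $\hat\omega(a,b,d)=\omega(a,b)+\omega(b,d)+\omega(d,a)$ for an alternating bi-multiplicative form $\omega$. Thus $b_1-b_2=\hat\omega+\delta\psi$, and by averaging we may take $\psi$ alternating and $T^\pm$-invariant. Any two points are exchanged by an element of $T^\pm$, so $\psi=0$.

The solution $x\mapsto\omega(x,1-x)$ on $k'$ is Galois invariant and vanishes on $k$. Its cocycle takes the value $-\hat\omega(a,b,d)$ at $(\tau,a,b,d)$; by invariance it is enough to check this for $a=\infty$, where it is immediate. Adding this solution to $\tilde f$, we arrange that $b_1=b_2$. Every element of $k'\setminus k$ lies in the $\PGL_2k$-orbit of $\tau$, so now $\|\tilde f\|_\infty=\|f\|_\infty$.

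If $\tilde f$ was bounded from the start, then $\omega$ is bounded, hence zero. So $b_1=b_2$, which proves uniqueness.
\end{proof}

\section{The gauge of a maximal tetrahedron}\label{sec:gauge}

From here through Section \ref{sec:place}, the field $k$ is quadratically closed of characteristic different from $2$, and $f\in\cZ(k)$ and $\alpha\in k$ satisfy
\[f(\alpha)=\|f\|_\infty=1.\]
Let $A\subset k$ be the subring generated by $1/2$, $\alpha^{\pm1}$ and $(1-\alpha)^{-1}$, and let $G_A$ be the image of $\GL_2A$ in $\PGL_2k$. The letter $C$ denotes large constants, which may change from line to line.

\subsection{Moving the vertices}
A $4$-tuple is \emph{regular} if it lies in the $G_A$-orbit of $(\infty,0,1,\beta)$ for some $\beta\in\{\alpha,1-\alpha^{-1},(1-\alpha)^{-1}\}$. Even permutations preserve regularity, and $c=1$ on regular tuples.

\begin{lemma}\label{hexagon}
Let $(p_0,\dots,p_3)$ be regular. There are a constant $C$ and finite sets $S_i\subset\{r\in G_A:r(p_i)=\alpha\}$ such that for all $x_0,\dots,x_3\in\PP(k)$,
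\[1-c(x_0,\dots,x_3)\le C\max_i\max_{r\in S_i}\big(1-f(r(x_i))\big).\]
\end{lemma}
\begin{proof}
Put $\theta=1-c\ge0$. We prove, for all regular tuples at once, the statement in which only a prescribed set of vertices is moved, by induction on the size of that set. For one vertex it holds by definition.

Suppose at least two vertices are moved. After an even permutation the tuple is $(p,p',a_0,a_1)$, with $p$ moved to $x$ and $p'$ to $x'$. There is a closed cycle $a_0,\dots,a_5$ such that every $(p,p',a_j,a_{j+1})$ is regular. Indeed, for $(p,p')=(\infty,0)$, one takes a multiple of a cyclic shift of
\[1,\ \alpha,\ \alpha-1,\ -1,\ -\alpha,\ 1-\alpha.\]
Let $(a_j')$ be this cycle with $a_0$ and $a_1$ moved, if they are to be moved. The cocycle identity shows that $h(y,y')=\sum_jc(y,y',a'_j,a'_{j+1})$ satisfies $h(y,y')+h(y',y'')=h(y,y'')$. Hence $h(x,x')=h(x,p')+h(p,x')-h(p,p')$, and so
\[\theta(x,x',a_0',a_1')\le\sum_j\big(\theta(x,p',a_j',a_{j+1}')+\theta(p,x',a_j',a_{j+1}')\big).\]
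Each term on the right is obtained from a regular tuple by making fewer of the original moves.
\end{proof}

\begin{proposition}\label{ring}
There are a finite set $S\subset\{r\in G_A:r(0)=\alpha\}$, a finite set $B\subset A\setminus\{0\}$ containing $\pm1,\pm2$ and generating $A$, and $C_0\ge2$, with the following property. Put
\[\vartheta(x)=\max_{r\in S}\big(1-f(r(x))\big),\qquad\vartheta_n(x)=\max_{b_1,\dots,b_n\in B}\vartheta(b_1\cdots b_nx).\]
Then $\vartheta(-1),\vartheta(\infty)\ge1$, and for $x,y\in k$ and $z\in\{x+y,\ xy,\ x/(1+y)\}$, whenever defined,
\begin{equation}\label{basic}
\vartheta(z)\le C_0\max\{\vartheta_1(x),\vartheta_1(y)\}.
\end{equation}
\end{proposition}
\begin{proof}
For $y\ne-1$ we have
\[f\Big(\alpha+\frac x{1+y}\Big)=c\big(\infty,\,-\alpha(1+y),\,(1-\alpha)(1+y),\,x\big).\]
This tuple is regular when $x=y=0$, and each moving entry is the image of $x$ or $y$ under an element of $G_A$. Lemma \ref{hexagon} gives a finite set $S$ for which $1-f(\alpha+\frac x{1+y})\le C\max\{\vartheta(x),\vartheta(y)\}$. Add $t\mapsto\alpha+\alpha t$ to $S$, so that $\vartheta(-1),\vartheta(\infty)\ge1$. For $a,b\in A$ we obtain
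\begin{equation}\label{test}
1-f\Big(\alpha+\frac{at}{1+bt}\Big)\le C\max\{\vartheta(at),\vartheta(bt)\}.
\end{equation}
When $bt=-1$ the right side is at least $2$, so it bounds every value of $1-f$.

Now let $g_y(t)$ be $t-y$ or $(1+y)t$, and let $z=g_y^{-1}(x)$. For $r\in S$ put $(p_0,p_1,p_2)=r^{-1}(\infty,0,1)$. Then $(p_0,p_1,p_2,0)$ is regular and
\[f(r(z))=c(g_yp_0,g_yp_1,g_yp_2,x).\]
Apply Lemma \ref{hexagon}. The matrix of $g_y$ is $I+yN$ with $N$ integral. So each function $r'(g_yp_i)$ that appears has the form $\alpha+ay/(1+by)$ with $a,b\in A$, and likewise for $r'(x)$. By \eqref{test}, the inequality \eqref{basic} holds for $x+y$ and $x/(1+y)$, with a suitable $B$.

Finally, if $y\ne-1$ then $xy=x/(1+y')-x$ with $y'=-y/(1+y)$. So \eqref{basic} holds for $xy$ after enlarging $B$ and $C_0$.
\end{proof}

For $z$ as in the proposition, \eqref{basic} gives
\begin{equation}\label{shift}
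\vartheta_n(z)\le C_0\max\{\vartheta_{n+1}(x),\vartheta_{n+1}(y)\},\qquad\vartheta_{2n}(x^2)\le C_0\vartheta_{n+1}(x).
\end{equation}
Define the \emph{gauge}
\[q(x)=\sum_{n\ge0}(4C_0^2)^{-n}\vartheta_n(x).\]
It is bounded, it vanishes at $0$, and it is positive at $\pm1$ and $\infty$. By \eqref{shift},
\begin{equation}\label{gauge}
q(x+y),\ q(xy),\ q\Big(\frac x{1+y}\Big)\le C\big(q(x)+q(y)\big),\qquad q(ax)\le C_a\,q(x)\quad(a\in A).
\end{equation}

\subsection{Producing small elements}
Let $r\in S$ and $b\in A\setminus\{0\}$. The three points of $r^{-1}\{\infty,0,1\}$ have reciprocals in $A$. So there are distinct $a_0,a_1,a_2\in A$ with
\begin{equation}\label{atinfinity}
f(r(b/y))=c(y,a_0,a_1,a_2)\quad\text{for all }y,\qquad c(\infty,a_0,a_1,a_2)=1.
\end{equation}

\begin{lemma}\label{additive}
For every $\eps>0$ there is a finite set $\Phi\subset A$ such that $\avg_{a\in\Phi}q\big(1/(x+a)\big)<\eps$ for all $x\in k$.
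\end{lemma}
\begin{proof}
Since $c\le1$, Lemma \ref{reflection} shows that the function \eqref{atinfinity} has average close to $1$ on every translate of a good F\o lner set of $(A,+)$. Only finitely many pairs $(r,b)$ matter for a given $\eps$.
\end{proof}

We also need a multiplicative version, with a rate. Put $\eta(w)=(w+w^{-1})^{-1}$. Given $v_1,\dots,v_d\in k^\times$, let $\Pi_N$ be the family of products $v_1^{m_1}\cdots v_d^{m_d}$ with $0\le m_i<N$, counted with multiplicity.

\begin{lemma}\label{multiplicative}
There are $v_1,\dots,v_d\in k^\times$ with $v_i+v_i^{-1}\in A$, and a constant $C$, such that
\[\avg_{u\in\Pi_N}q(\eta(xu))\le C/N\]
for all $x\in k^\times$ and all powers $N$ of $2$.
\end{lemma}
\begin{proof}
Put $M_n(N)=\sup_x\avg_{u\in\Pi_N}\vartheta_n(\eta(xu))$. We first choose the $v_i$ so that $M_5(N)\le C/N$. By \eqref{atinfinity} and \eqref{cone}, $\vartheta_5(\eta(w))$ is bounded by a finite sum of terms $c(\infty,w+w^{-1},a,a')$ with distinct $a,a'\in A$. Write $a=v+v^{-1}$ and $a'=v'+v'^{-1}$, and let $v_1,\dots,v_d$ list all $v$ and $v'$ that occur. Such a term equals $f(Y/X)$, where
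\[X=\frac{w-v^{-1}}{w-v'^{-1}},\qquad Y=\frac{w-v'}{w-v}.\]
These are distinct for every $w\in k^\times$. The relation \eqref{five} for $(X,Y)$ reads
\[f(Y/X)=g(w)-g(vv'w)+h(w)-h(vw/v'),\]
where $g(w)=f\big(\frac{w-v'}{w-v}\big)$ and $h(w)=f\big(\frac{v(v'w-1)}{w-v}\big)$. The average over $x\Pi_N$ telescopes, and is $O(1/N)$.

Next, $\eta(w^2)=\eta(w)^2/(1-2\eta(w)^2)$. For $n\ge5$ we have $n+3\le2(n-1)$, so \eqref{shift} gives
\[\vartheta_{n+1}(\eta(w^2))\le C_0\vartheta_{n+3}(\eta(w)^2)\le C_0^2\vartheta_n(\eta(w)).\]
If a denominator vanishes, the last term is at least $2$, so the resulting bound still holds. Now $x\Pi_{2N}$ is a union of $2^d$ families of the form $\{(x'u)^2:u\in\Pi_N\}$, because $k$ is quadratically closed. Therefore $M_{n+1}(2N)\le C_0^2M_n(N)$. Since $M_n(1)\le2$, induction gives $M_n(N)\le C(2C_0^2)^n/N$. Sum over $n$.
\end{proof}

\section{Continuity and splitting}\label{sec:continuity}

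We now pass to an ultrapower, where small elements become infinitesimal. Let $L$ be the ultrapower of $k$ along a non-principal ultrafilter on $\mathbb N$. Extend $f$, $c$ and $q$ to $L$ by ultralimits, and put
\[\fn=\{z\in L:q(z)=0\}.\]
By \eqref{gauge}, $\fn$ is an $A$-module closed under multiplication, and $1+\fn$ is a group. By \eqref{test}, $f=1$ on $\alpha+\fn$.

\subsection{Rings of bounded elements}

\begin{lemma}\label{bezout}
For every $z\in\fn$ there are a ring $\cO$ with $A\cup\fn\subset\cO\subset L$ and an ideal $\fm$ of $\cO$ with $z\in\fm\subset\fn$, such that the following holds. For any $x_1,\dots,x_l\in L$ there is $a\in\cO$ with $1/(x_i-a)\in\cO$ for all $i$.
\end{lemma}
\begin{proof}
Let $\Phi_j$ be given by Lemma \ref{additive} for $\eps=1/j$, and write $z=(z_n)$. Choose $j(n)\to\infty$ along the ultrafilter so slowly that $q(az_n)\le1/j(n)$ for every product $a$ of at most $j(n)$ elements of $\Phi_{j(n)}$. Let $A'\subset L$ be the ring generated by $A$ and the ultraproduct of the sets $\Phi_{j(n)}$. Put
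\[\fm=\{x\in L:A'x\subset\fn\},\qquad\cO=\{x\in L:x\fm\subset\fm\}.\]
Then $z\in\fm\subset\fn$, and $\cO$ contains $A'$ and $\fn$. Lemma \ref{additive}, applied in each coordinate, gives $a\in A'$ with $1/(x_i-a)\in\fn$ for all $i$.
\end{proof}

If $t=1/(x-a)$, then $x=(1+at)/t$. So every point of $\PP(L)$ is represented by a unimodular vector in $\cO^2$. Thus $\cO$ is a B\'ezout domain with fraction field $L$. In particular, it is integrally closed, its localizations at primes are valuation rings, and its finitely generated torsion free modules are free. Also $1+\fm\subset\cO^\times$, so every maximal ideal contains $\fm$.

Two points of $\PP(L)$ are \emph{apart} if the determinant of their unimodular representatives is a unit, and \emph{congruent} if it lies in $\fm$. By the lemma, there is a point apart from all members of any given finite set.

\subsection{Continuity}

\begin{lemma}\label{vanishing}
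The solution $f$ vanishes on $\fn$.
\end{lemma}
\begin{proof}
Let $v\in\fn$ and $u\in\alpha+\fn$. In \eqref{abel}, the first term on each side equals $1$. Applying $f(t)=-f(t/(t-1))$ to the last term, we get
\[f(v)=f(uv)-f\Big((1-u)\frac v{v-1}\Big).\]
The maps $u\mapsto(1+z)u+z'$, with $z,z'\in\fn$, form a solvable group acting on $\alpha+\fn$. For each $s\in1+\fn$, it contains the map multiplying $u$ by $s$ and the map multiplying $1-u$ by $s$. Averaging over $u$ with an invariant mean shows that $f(sv)=f(v)$.

Now \eqref{abel} gives $f(vv')=0$ for all $v,v'\in\fn$. Every $z\in\fn$ is such a product: in the proof of Lemma \ref{bezout}, choose $a\in A'$ with $1/a\in\fn$ and write $z=(az)(1/a)$.
\end{proof}

\begin{proposition}\label{congruent}
Let $(\cO,\fm)$ be as in Lemma \ref{bezout}. If $x,x'\in\PP(L)$ are congruent, then $f(x)=f(x')$.
\end{proposition}
\begin{proof}
The function $J(a,b,d)=c(a,b,d,x)-c(a,b,d,x')$ is an alternating $2$-cocycle. We show that it vanishes whenever $a,b,d$ are pairwise apart. Call a point \emph{good} if it is apart from $x$, and hence from $x'$.

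\para{Case 1: all three points are good} One of the cross ratios of $x,x',a,b$ is $\frac{[xx'][ab]}{[xa][x'b]}\in\fm$. So $c(x,x',a,b)=0$ by Lemma \ref{vanishing}. The same holds for the other two pairs, and the cocycle identity gives $J(a,b,d)=0$.

\para{Case 2: $b$ and $d$ are good} Use $\GL_2\cO$ to put $(d,b,a)=(\infty,0,1)$, so that $|J(a,b,d)|=|f(x)-f(x')|$. Fix $n$, and suppose first that $x$ is apart from every $2^n$th root of unity $\zeta\ne1$. Then $-x^{2^j}$ is apart from $0,1,\infty$ for $j<n$. By Case 1 and \eqref{dup},
\[f(x^{2^n})-f(x'^{2^n})=2^n\big(f(x)-f(x')\big),\]
so $|J(a,b,d)|\le2^{1-n}$.

In coordinates where instead $(a,b)=(\infty,0)$, the extra hypothesis says that $d$ is apart from the points $(1-\zeta^{-1})x$. Here $1-\zeta^{-1}$ is a unit, because it divides $2$. Given arbitrary $a,b,d$ as in this case, we can thus choose a good point $d'$, apart from $a,b,d$, such that the hypothesis holds for $(a,b,d')$ and $(a,d,d')$. Since $J(b,d,d')=0$, we get $|J(a,b,d)|\le2^{2-n}$. Let $n\to\infty$.

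\para{Case 3: $d$ is good} Put $(a,b)=(\infty,0)$. By Case 2, the number $J(\infty,0,d)=f(x/d)-f(x'/d)$ is the same for all $d$ apart from $0,\infty,x$. Call it $j(x,x')$. Choose $d$ so that both $\pm d$ are allowed. Then $d^2$ is apart from $x^2$, and \eqref{dup} gives $j(x^2,x'^2)=4j(x,x')$. Since $j$ is bounded on congruent pairs, it vanishes.

\medskip
The general case follows from Case 3 and the cocycle identity, using a good fourth point. Now take $(a,b,d)=(\infty,0,1)$.
\end{proof}

\begin{corollary}\label{uniform}
Suppose $z_n\in k$ and $q(z_n)\to0$. Then $\sup_{x\in k}|f(x+z_n)-f(x)|\to0$, and $q(vz_n)\to0$ for every $v\in k$ integral over $A$.
\end{corollary}
\begin{proof}
Apply Lemma \ref{bezout} to $z=(z_n)$. For every $x\in L$ the points $x$ and $x+z$ are congruent. Also $v\in\cO$, so $vz\in\fm$. Both limits therefore vanish along the ultrafilter, which was arbitrary.
\end{proof}

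\subsection{Splitting along an idempotent}

\begin{proposition}\label{splitting}
Let $(\cO,\fm)$ be as in Lemma \ref{bezout}, and suppose that $\cO/\fm=R_+\times R_-$. Then $f=f_++f_-$ with $f_\pm\in\cZ(L)$, where $f_\pm(x)$ depends only on the image of $x$ in $\PP(R_\pm)$, and $\|f_+\|_\infty+\|f_-\|_\infty=1$.
\end{proposition}
\begin{proof}
For $x,y\in\PP(L)$, let $x*y$ be a point that agrees with $x$ over $R_+$ and with $y$ over $R_-$. It exists because unimodular vectors lift modulo $\fm$. By Proposition \ref{congruent}, $f(x*y)$ is well defined.

Call a $5$-tuple in $\PP(L)$ \emph{admissible} if no three entries are equal, and \emph{stable} if this remains true modulo every maximal ideal of $\cO$. We claim that $\GL_2L$ moves any admissible tuple to a stable one. Choose representatives $e_0,\dots,e_4\in L^2$, and let $M$ be the $\cO$-module generated by the vectors
\[\det(e_i,e_j)\det(e_l,e_m)\,e_n,\qquad\{i,j,l,m,n\}=\{0,\dots,4\}.\]
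Up to homothety, $M$ is independent of the representatives and of the coordinates. Given a maximal ideal $\fp$, use the coordinates that Lemma \ref{center} provides for $\cO_\fp$, and take the $e_i$ primitive. Any four of the points can then be split into two pairs, each with distinct reductions, so $M_\fp=\cO_\fp^2$. Hence the tuple is stable with respect to a basis of the free module $M$.

For a stable tuple, the numerator and denominator of each cross ratio form a unimodular vector, so cross ratios commute with reduction. Gluing two stable tuples entry by entry gives a stable tuple. Consequently, if $r_i$ and $r_i'$ are the cross ratios of the $i$th faces of any two admissible tuples, then
\begin{equation}\label{glued}
\sum_i(-1)^if(r_i*r_i')=0.
\end{equation}

For every $x\in\PP(L)$, some admissible tuple with its last two entries equal has cross ratios $(1,1,1,x,x)$. Use it as the first tuple in \eqref{glued}, and use $(\infty,0,1,y,y')$ with $y\neq y'$ as the second. We find that $f(x*y)-f(x*y')$ is independent of $x$. Therefore
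\[f(x*y)=f_+(x)+f_-(y),\qquad\text{where }f_+(x)=f(x*1),\quad f_-(y)=f(1*y).\]
Using such a degenerate tuple as the second one instead, we see that $f_+$ satisfies \eqref{five} for all distinct $x,y\in\PP(L)$. The symmetries follow away from $0,1,\infty$. The cases $y=0$ and $x=0$ of \eqref{five} then give $f_+(\infty)=0$ and $f_+(0)=0$. So $f_+$ is a solution, and likewise $f_-$. Finally, $\|f_+\|_\infty+\|f_-\|_\infty=\sup_{x,y}f(x*y)=1$.
\end{proof}

\section{Extreme solutions and volume classes}\label{sec:extreme}

In Sections \ref{sec:dichotomy} and \ref{sec:place} we assume, in addition, that $f$ is an extreme point of the unit ball of $\cZ(k)$. We show that $f$ comes from a complex place, and then deduce the main theorem.

\subsection{Every element is small or large}\label{sec:dichotomy}

\begin{lemma}\label{sign}
Let $s\in L$ satisfy $s^2\in1+\fn$. Then $\min_\pm q(\pm x-1)\le2q(x/s-1)$ for every $x\in k$.
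\end{lemma}
\begin{proof}
Apply Lemma \ref{bezout} to $s^2-1$. Since $\cO$ is integrally closed, $s\in\cO^\times$. Since $2$ is a unit, $\cO/\fm=R_+\times R_-$ with $s=\pm1$ in $R_\pm$. Let $f_\pm$ be as in Proposition \ref{splitting}, and put $t_\pm=\|f_\pm\|_\infty$. Extremality gives $f_\pm|_k=t_\pm f$. Replacing $(s,x)$ by $(-s,-x)$ if necessary, assume $t_+\ge1/2$.

Let $r\in S$ and $b\in A$. The points $y=r(b(x-1))$ and $y'=r(b(x/s-1))$ have the same image in $\PP(R_+)$, because the affine map $t\mapsto(t+b(1-s))/s$ is the identity over $R_+$. Since $y\in\PP(k)$ and $f_-\le t_-$,
\[t_+\big(1-f(y)\big)=t_+-f_+(y')\le1-f(y').\]
Hence $t_+\,q(x-1)\le q(x/s-1)$.
\end{proof}

\begin{proposition}\label{dichotomy}
For every $\eps>0$ there is a finite set $\Psi=\Psi^{-1}\subset k^\times$ of elements integral over $A$ with the following property. For every $x\in k^\times$ there is $u\in\Psi$ such that $q(xu)<\eps$ or $q(1/xu)<\eps$.
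\end{proposition}
\begin{proof}
Put $s(w)=(w-w^{-1})/(w+w^{-1})$. Direct computation gives
\begin{equation}\label{tanh}
s(w)^2=1-4\eta(w)^2,\qquad\frac{s(w)}{s(w^2)}=1-2\eta(w)^2,\qquad s(w)s(vw)=1-2(v+v^{-1})\eta(w)\eta(vw).
\end{equation}
Let $N$ be a large power of $2$. Constants below do not depend on $N$ or $x$.

Choose $u\in\Pi_N$ and $u_0,u_1,\ldots\in\Pi_2$ uniformly and independently, and put
\[w_0=\sqrt x\,u,\qquad w_{n+1}=w_n^2u_n.\]
Then $w_n$ is uniformly distributed on a translate of $\Pi_{2^nN}$. By Lemma \ref{multiplicative}, the variable
\[Z_n=q(\eta(w_n))+\sum_{u'\in\Pi_2}q(\eta(w_n^2u'))\]
has expectation at most $C2^{-n}/N$. So $\sum_n2^{n/2}Z_n$ has expectation at most $C/N$. Fix an outcome with $Z_n\le C2^{-n/2}/N$ for all $n$.

For large $N$, the values of $s$ at all points occurring in the $Z_n$ lie in $k^\times$, by the first identity in \eqref{tanh}. Put $s_n=s(w_n)$ and $\nu(t)=q(t-1)$. By \eqref{gauge}, there is $C_1\ge1$ with $\nu(tt')\le C_1(\nu(t)+\nu(t'))$. One passes from $w_n$ to $w_{n+1}$ by one squaring and at most $d$ multiplications by the $v_i$. Since $v_i+v_i^{-1}\in A$, the formulas \eqref{tanh} and \eqref{gauge} give $\nu(s_n/s_{n+1})\le CZ_n$.

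We multiply these estimates dyadically, as one does for quasi-norms. Group the factors $s_n/s_{n+1}$ into consecutive blocks $P_0,P_1,\dots$ of lengths $1,2,4,\dots$, the last possibly incomplete. Inside $P_j$ we lose a factor of at most $(2C_1)^j$. Bracketing the product as $P_0(P_1(\cdots))$ gives, for every $n$,
\[\nu(s_0/s_n)\le\frac CN\sum_{j\ge0}C_1^{j+1}(2C_1)^j\,2^{-(2^j-1)/2}\le\frac{C'}N.\]

The element $s_\infty=(s_n)\in L$ has square in $1+\fn$, because $Z_n\to0$. Lemma \ref{sign} gives $q(\pm s_0-1)\le2C'/N$ for one choice of sign. Since $xu^2=(1+s_0)/(1-s_0)$, either $xu^2$ or its inverse has gauge $O(1/N)$. Take $\Psi=\{u^{\pm2}:u\in\Pi_N\}$. Its elements are integral over $A$, because the $v_i^{\pm1}$ are.
\end{proof}

\subsection{Recovering the place}\label{sec:place}
A non-discrete Hausdorff field topology has \emph{type V} if, for every neighborhood $U$ of $0$, the products of two elements outside $U$ avoid some neighborhood of $0$. By a theorem of Kowalsky--D\"urbaum and Fleischer, such a topology is defined by an absolute value or by a valuation \cite[Theorem B.1]{EP}.

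\begin{proposition}\label{place}
There are a field $K$ with an absolute value and a surjective place $\sigma:k\to K\cup\{\infty\}$, finite on $A$, such that $\sigma(A)$ is unbounded, and $q(z_n)\to0$ if and only if $|\sigma(z_n)|\to0$.
\end{proposition}
\noindent Here surjective means that $K$ is the residue field.
\begin{proof}
Let $\fo$ be the set of $x\in k$ such that $q(xz)\to0$ as $q(z)\to0$. It is a ring by \eqref{gauge}. By Corollary \ref{uniform}, it contains $A$ and all the sets $\Psi$. Lemma \ref{additive} provides non-zero $a\in A$ with $q(1/a)$ arbitrarily small. So for each $\eps$, with its set $\Psi$, we can choose a non-zero $a\in A$ such that
\begin{equation}\label{choicea}
q(u/a)<\eps\quad\text{for all }u\in\Psi.
\end{equation}
Let $C\geq1$ be the constant in \eqref{gauge}. Fix $\eps_0>0$ with $C(2C+1)\eps_0<q(1)$, and put $U=\{x\in k:q(x)<\eps_0\}$.

We claim that $\sup_{x\in U}q(xz)\to0$ as $q(z)\to0$. Let $\eps<\eps_0$, and choose $\Psi$ and $a$ as above. If $q(z)$ is small enough, then $zau\in U$ for all $u\in\Psi$. For $x\in U$ with $xz\ne0$ we then have $q(xzau)<2C\eps_0$. By the choice of $\eps_0$, the inverse of $xzau$ is not in $U$. Proposition \ref{dichotomy} therefore gives $u$ with $q(xzau)<\eps$, and \eqref{choicea} gives $q(xz)<2C\eps$. This proves the claim. In particular $U\subset\fo$.

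The set $\fp=\{x\in k:q(x)=0\}$ is a proper ideal of $\fo$. If $x\notin\fo$, then $xu/a\notin U$ for all $u\in\Psi$. Hence $q(a/xu)<\eps$ for some $u$, and $q(1/x)<2C\eps$. As $\eps$ is arbitrary, $1/x\in\fp$. So $\fo$ is a valuation ring with maximal ideal $\fp$. Let $\sigma$ be the associated place, with residue field $K$.

By \eqref{gauge}, the images of the sets $\{q<\eps\}$ are a neighborhood basis at $0$ for a Hausdorff field topology on $K$, and $q(z_n)\to0$ if and only if $\sigma(z_n)\to0$. The topology is not discrete, because inverses of elements of $\sigma(A)$ accumulate at $0$. Let $W=\sigma(\Psi U)$, where $\Psi$ corresponds to $\eps_0$. By the claim $W$ is bounded, and it contains $x$ or $1/x$ for every $x\in K^\times$. Every neighborhood of $0$ contains $gW$ for some $g\ne0$, so the inverses of elements outside it lie in the bounded set $g^{-1}W$. Thus the topology has type V.

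Suppose it is defined by a valuation. The ring $\sigma(A)$ is unbounded and finitely generated, so the negative powers of one of its generators tend to $0$. The value group then has a largest proper convex subgroup. The corresponding coarsening has rank one and defines the same topology. In every case, the topology comes from an absolute value.
\end{proof}

\begin{theorem}\label{extreme}
There is $\sigma\in X_k$ such that $f=v_3^{-1}D\circ\sigma$.
\end{theorem}
\begin{proof}
Let $\sigma$ and $K$ be as in Proposition \ref{place}. By Corollary \ref{uniform}, $f=f_0\circ\sigma$ for a uniformly continuous solution $f_0$ on the quadratically closed field $K$. We continue to write $\alpha$ for $\sigma(\alpha)$.

Suppose that $K$ is non-archimedean. Since $\sigma(A)$ is unbounded, one of $2$, $\alpha$, $1-\alpha$ has absolute value different from $1$. Replacing $\alpha$ by $1-\alpha^{-1}$ or $(1-\alpha)^{-1}$ if necessary, we may assume
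\[|\alpha|\le1=|1-\alpha|,\qquad|2\alpha|<1.\]
We claim that $f_0(x')=1$ whenever $|x'/\alpha-1|<1$. Put
\[m(\rho)=\sup\{f_0(x):|x/x'-1|\le\rho\}.\]
Then $m(\rho)=1$ for some $\rho<1$. By continuity, it suffices to show that $m(\rho^2)\ge2m(\rho)-1$ for all $\rho<1$. Let $0<|x/x'-1|\le\rho$, and consider
\[x(y)=\crr(y,0,1,x)=x\Big(1+\frac{x-1}{y-x}\Big).\]
There is $y_0$ with $x(y_0)=x'$, and $|y_0-x|\ge1/\rho$. The ultrametric inequality gives $|x(y)/x'-1|\le\rho^2$ for all $y\in y_0+\Z+\Z x$. Lemma \ref{reflection}, applied with F\o lner sets of $\Z+\Z x$, now yields $2f_0(x)\le m(\rho^2)+1$. This proves the claim.

If $|2|<1$, the claim gives $f_0(-\alpha)=1$, and then $f_0(\alpha^2)=4$ by \eqref{dup}. If $|\alpha|<1$, put $u_n=\sqrt\alpha/(1+n\sqrt\alpha)$. The claim and \eqref{dup} give
\[1=f_0(u_n^2)=2f_0(u_n)-2f_0(u_{n+1})\quad\text{for all }n\geq0.\]
Both conclusions contradict $\|f_0\|_\infty=1$.

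So $K$ is archimedean. By Ostrowski's theorem it is a subfield of $\C$ with the usual topology, and it is dense because it contains $\Q(i)$. Thus $f_0$ extends to a continuous solution on $\C$ of norm $1$. By Theorem \ref{bloch}, $f_0=\pm D/v_3$. Conjugating $\sigma$ if necessary removes the sign.
\end{proof}

\subsection{The computation}

\begin{theorem}\label{thm:main}
For every field $k$, the map $\mu\mapsto f_\mu$ is a bijection $\mathcal M^-(X_k)\to\cZ(k)$, and $\|f_\mu\|_\infty=v_3\|\mu\|$.
\end{theorem}
\begin{proof}
If $k$ is finite or has characteristic $2$, both sides vanish. Assume otherwise.

\para{Surjectivity} The set $\mathcal C=\{f_\mu:\|\mu\|\le1/v_3\}$ is convex and pointwise compact. It contains every $v_3^{-1}D\circ\sigma$, since $D\circ\sigma$ corresponds to the measure $\frac12(\delta_\sigma-\delta_{\bar\sigma})$. Suppose that $f\notin\mathcal C$ has norm $1$. By Hahn--Banach there is a finite linear combination $\xi$ of point evaluations with $\xi(f)>\max_{\mathcal C}\xi$.

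On an ultrapower of $k$, the ultralimit of $f$ takes the value $1$ at some $\alpha$. By Lemma \ref{quadratic} and Zorn's lemma, it extends with norm $1$ to a quadratically closed field $k'$. The elements of the unit ball of $\cZ(k')$ with value $1$ at $\alpha$ form a closed face. On this face, $\xi$ attains its maximum at an extreme point $f'$, so $\xi(f')\ge\xi(f)$. But $f'|_k\in\mathcal C$ by Theorem \ref{extreme}, a contradiction.

\para{The norm} We may assume that $k$ has characteristic zero, since otherwise $X_k$ is empty. Suppose first that $i\in k$, and let $X^+=\{\sigma:\sigma(i)=i\}$. Then $f_\mu=\int_{X^+}D\circ\sigma\,d\lambda$, where $\lambda=2\mu|_{X^+}$ has the same norm as $\mu$.

Let $\mathcal B$ be the family of Borel sets $E\subset X^+$ for which there are $e_n\in k$ with $\sigma(e_n)\to1_E(\sigma)$ in $|\lambda|$-measure. It is closed under complements, finite intersections and limits in measure, so it is a $\sigma$-algebra containing the null sets. Let $x\in k$, and let $\Delta\subset\C$ be a disc such that $\{\sigma:\sigma(x)\in\partial\Delta\}$ is null. Choose affine maps $\ell_n$ over $\Q(i)$ converging to one that takes $\Delta$ to the unit disc, with $\ell_n(x)^n\ne-1$. The elements $e_n=1/(1+\ell_n(x)^n)$ show that $\{\sigma:\sigma(x)\in\Delta\}\in\mathcal B$. These sets generate the Baire $\sigma$-algebra. As $\lambda$ is Radon, $\mathcal B$ contains every Borel set.

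Take $e_n$ for the positive set of a Hahn decomposition of $\lambda$, and take $\zeta_n\in\Q(i)$ tending to $e^{i\pi/3}$. Then
\[f_\mu\big(\zeta_ne_n+\bar\zeta_n(1-e_n)\big)\longrightarrow v_3\|\lambda\|.\]

If $i\notin k$, each place of $k$ extends uniquely to a place of $k(i)$ sending $i$ to $i$. This identifies $X_k$ with the space $X^+$ of $k(i)$. Because $\mu$ is odd, $\int_{X^+}D\circ\sigma\,d\mu$ is a Galois invariant extension of $f_\mu$. It has norm $v_3\|\mu\|$ by the previous case, and the same norm as $f_\mu$ by Lemma \ref{quadratic}. The norm identity implies injectivity.
\end{proof}

\section{Borel classes, applications, and questions}\label{sec:applications}

We finish by deriving the remaining statements of the introduction.

\subsection{The groups $\PSL_n\C$}

\begin{lemma}\label{dense}
If $k\subset\C$, the restrictions of field automorphisms of $\C$ are dense in $X_k$.
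\end{lemma}
\begin{proof}
Let $\sigma\in X_k$ and $x_1,\dots,x_m\in k$. After inverting some $x_i$, all $\sigma(x_i)$ are finite. They define a complex point of the $\Q$-variety with coordinate ring $\Q[x_1,\dots,x_m]$. By Baire's theorem, the complex points lying on no proper $\Q$-subvariety are dense. Each of them gives an embedding of $\Q(x_1,\dots,x_m)$, which extends to an automorphism of $\C$.
\end{proof}

Put $\kappa_n=n(n^2-1)/6$. The center is amenable, so we identify the bounded cohomology of $\GL_n\C$ with that of $\PSL_n\C$. Let $j_n:\GL_2\C\to\GL_n\C$ be the corner inclusion. By \cite[Theorem 2 and Proposition 21]{BBI}, the class $\beta_n$ has norm $\kappa_nv_3$, attained by a cocycle $B_n$, and
\[j_n^*\beta_n=[\vol_3],\qquad\iota_n^*\beta_n=\kappa_n[\vol_3].\]

\begin{theorem}\label{thm:borel}
For each $f\in\cZ(\C)$ there is exactly one class $\beta_n^f\in\Hb3(\PSL_n\C)$ with $j_n^*\beta_n^f=f$. It is represented by a bounded pointwise limit of linear combinations of Galois conjugates of $B_n$. Moreover $\iota_n^*\beta_n^f=\kappa_nf$ and $\|\beta_n^f\|_\infty=\kappa_n\|f\|_\infty$.
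\end{theorem}
\begin{proof}
Injectivity of $j_n^*$ is the usual stability argument; compare \cite{MonodStab}. Let $Y_p$ be the set of $(p+1)$-tuples in general position in $\mathbb P^{n-1}(\C)$. Coning from a generic point along an ultrafilter gives a bounded contraction of the augmented complex $\ell^\infty(Y_\bullet)$. Hence there is a spectral sequence
\[E_1^{p,m}=\Hb m(\GL_n\C;\ell^\infty(Y_p))\ \Longrightarrow\ \Hb{p+m}(\GL_n\C).\]
For $p\le n$ the action on $Y_p$ is transitive. Modulo a solvable normal subgroup, the stabilizer is $\GL_{n-p-1}\C$, read as trivial when $p\ge n-1$. So $E_1^{p,m}=\Hb m(\GL_{n-p-1}\C)$ in this range, and $E_2^{p,0}=E_1^{p,1}=0$ for $1\le p\le n$. It follows that $\Hb2(\GL_n\C)$ injects into $\Hb2(\GL_{n-1}\C)$ for $n\ge2$, so these groups all vanish. In turn, $\Hb3(\GL_n\C)$ injects into $\Hb3(\GL_{n-1}\C)$ for $n\ge3$.

Take $B_2(g_0,\dots,g_3)=D(\crr(g_0\infty,\dots,g_3\infty))$, and choose bounded cochains $h,h'$ with
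\[j_n^*B_n=B_2+\delta h,\qquad\iota_n^*B_n=\kappa_nB_2+\delta h'.\]
By Theorem \ref{thm:main} and Lemma \ref{dense}, $f$ is the pointwise limit of a net of finite sums $\sum a_iD\circ\sigma_i$, where the $\sigma_i$ are automorphisms and $\sum|a_i|\le\|f\|_\infty/v_3$. Apply $\sum a_i\sigma_i^*$ to $B_n$, $h$ and $h'$, and pass to a pointwise convergent subnet. The maps $j_n$ and $\iota_n$ are defined over $\Q$, so the limiting cocycle gives a class $\beta_n^f$ with the stated pullbacks and norm at most $\kappa_n\|f\|_\infty$. Equality holds because $\iota_n^*$ does not increase norms.
\end{proof}

\subsection{The span of the volume classes}

\begin{proof}[Proof of Corollary \ref{intro:farre}]
We have $\PSL_2\C=\PGL_2\C$. For $\PSL_2\R$, compute with alternating cochains on $\PP(\R)$. The invariant ones on triples are multiples of the orientation cocycle, so they have zero coboundary. Four cyclically ordered points are exchanged in adjacent pairs by an orientation reversing M\"obius map, and this permutation is even. So invariant alternating functions on $4$-tuples are $\PGL_2\R$-invariant. Thus $\Hb3(\PSL_2\mathbb K)=\cZ(\mathbb K)$ in both cases.

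The class $\sigma^*[\vol_3]$ corresponds to $\frac12(\delta_\sigma-\delta_{\bar\sigma})$, which gives the norm formula. There are $2^{\#\R}$ embeddings of $\mathbb K$ in $\C$, and only $2^{\#\R}$ real functions on $\mathbb K$, which gives the dimension. Pointwise density follows from Theorem \ref{thm:main} and Lemma \ref{dense}.

The norm closure of the span consists of atomic measures. Fix a transcendental $t\in\mathbb K$. The map $\sigma\mapsto\sigma(t)$ sends $X_{\mathbb K}$ onto $\PP(\C)$, since its image is compact and dense. Lift Lebesgue measure on a disc in the upper half plane to a positive measure on $X_{\mathbb K}$. Its odd part is non-zero and has no atoms.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:dual}]
The dual of the semi-normed space $\mathcal P(k)\otimes\R$ is $\cZ(k)$. So the formula follows from Hahn--Banach and Theorem \ref{thm:main}. By injectivity in that theorem, no non-zero odd measure annihilates all the functions $\sigma\mapsto D(\sigma\xi)$. They are therefore dense among the odd continuous functions.
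\end{proof}

\subsection{Higher degrees}
Our argument uses the absence of coboundaries in degree three: a class is a single function, and we can study it near its maximum. It gives no information about the next degree.

\begin{question}
Does $\Hb4(\PGL_2k)$ vanish for every field $k$?
\end{question}

A positive answer would give the five-term relation Hyers--Ulam stability among bounded functions with the usual symmetries. By Theorem \ref{intro:main}, every such approximate solution would then be uniformly close to an average of dilogarithms.

\begin{thebibliography}{99}
\bibitem{Bloch} S. Bloch, \emph{Higher regulators, algebraic $K$-theory, and zeta functions of elliptic curves}, CRM Monograph Series 11, Amer. Math. Soc., 2000.
\bibitem{BBI} M. Bucher, M. Burger and A. Iozzi, \emph{The bounded Borel class and $3$-manifold groups}, Duke Math. J. 167 (2018).
\bibitem{BucherMonod} M. Bucher and N. Monod, \emph{The bounded cohomology of $\mathrm{SL}_2$ over local fields and $S$-integers}, Int. Math. Res. Not. (2019), arXiv:1609.05013.
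\bibitem{BM} M. Burger and N. Monod, \emph{On and around the bounded cohomology of $\mathrm{SL}_2$}, in Rigidity in dynamics and geometry, Springer, 2002.
\bibitem{EP} A. J. Engler and A. Prestel, \emph{Valued fields}, Springer, 2005.
\bibitem{Farre} J. Farre, \emph{Borel and volume classes for dense representations of discrete groups}, arXiv:1811.12761.
\bibitem{MonodBook} N. Monod, \emph{Continuous bounded cohomology of locally compact groups}, Lecture Notes in Math. 1758, Springer, 2001.
\bibitem{MonodStab} N. Monod, \emph{Stabilization for $\mathrm{SL}_n$ in bounded cohomology}, Contemp. Math. 347, Amer. Math. Soc., 2004.
\bibitem{Flatmates} N. Monod, \emph{Flatmates and the bounded cohomology of algebraic groups}, arXiv:2407.01709.
\bibitem{MZ} N. Monod and Z. Zhou, \emph{Johnson's dimension problem, bounded cohomology of free groups, and a convex splitting}, arXiv:2612.34396.
\bibitem{Soma} T. Soma, \emph{Bounded cohomology of closed surfaces}, Topology 36 (1997), 1221--1246.
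\bibitem{Suslin} A. A. Suslin, \emph{$K_3$ of a field, and the Bloch group}, Proc. Steklov Inst. Math. 183 (1991), 217--239.
\bibitem{Thurston} W. P. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.
\end{thebibliography}

\end{document}
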